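\documentclass[10pt,reqno]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ed}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\uL}{\underline{L}}
\newcommand{\uchi}{\underline{\chi}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{\textsc{Mass Aspect Function and the Third Law for Extremal Kerr--Newman Black Holes}}
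\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Reall proved that an extremal Reissner--Nordstr\"om horizon cannot enclose a compact region if matter carries no more charge than mass. We show that any amount of rotation destroys this third law. For the Einstein--Maxwell--Vlasov system with particles of mass $\fm>0$ and charge $\fe>0$, an extremal Kerr--Newman black hole of positive charge has a smooth compact interior if and only if $a\neq0$ or $\fe>\fm$. The interior can be chosen to contain a subextremal black hole. If $\fm^2<\fe^2(1+\frac{a^2}{18M^2})$, the extremal black hole also develops from data on $\mathbb{R}^3$ free of trapped and marginally trapped surfaces. The main step is to choose a lapse and a cross-section of the horizon for which the mass aspect function of the infalling matter is constant.
\end{abstract}

\tableofcontents

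\section{Introduction}

The third law of black hole mechanics was proposed by Bardeen, Carter and Hawking in \cite{BCH}. In the form given to it by Israel in \cite{I}, it says that a subextremal black hole cannot become extremal within finite advanced time. Thin charged shells violate it \cite{FH}, and Kehle and Unger showed that regular matter does too. They formed extremal Reissner--Nordstr\"om black holes from a charged scalar field in \cite{KU1}, and from Vlasov particles of sufficiently small mass in \cite{KU3}. Their conjecture in \cite{KU2} that the law fails in vacuum was supported by the five-dimensional numerical solutions of \cite{CGRS}, and the extremal Kerr horizon has recently been treated by Czimek in \cite{Cz}.

A third law does survive when the matter obeys the local mass--charge inequality of Gibbons and Hull \cite{GH}. This requires $\cE\geq(|J|^2+q^2)^{1/2}$ for the densities of energy, momentum and charge of the matter in every frame.

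\begin{theorem}[Reall \cite{R}]\label{thm reall}
In an Einstein--Maxwell spacetime whose matter obeys the local mass--charge inequality, a surface with the metric, extrinsic curvature and Maxwell field of a cross-section of an extremal Reissner--Nordstr\"om horizon is not the boundary of a compact spacelike hypersurface.
\end{theorem}

Related laws with a negative cosmological constant are proved in \cite{MR} \cite{MRS}. The proof of theorem \ref{thm reall} uses the supersymmetry of the extremal Reissner--Nordstr\"om solution, which no other member of the extremal Kerr--Newman family $M^2=a^2+Q^2$ has. To our knowledge, it has been open for which $0<|a|<M$ the law holds, and in particular whether it holds for slow rotation. In this paper, we answer this question for the whole family.

Our method comes from the constant mass aspect function foliation. It goes back to Christodoulou and Klainerman \cite{CK}, and was developed on null hypersurfaces by Sauter \cite{S} and by Le \cite{L} with the null Penrose inequality in view. In \cite{L}, the lapse is fixed by an elliptic equation which makes the mass aspect function equal to its mean value, and the position of a leaf is tied to its transversal null expansion by a second elliptic equation. We use the same two freedoms on the extremal horizon. They turn the pointwise mass--charge inequality for a shell of matter into one inequality between mean values, and rotation makes that inequality strict.

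\begin{definition}[Rough version of compact interior, see definition \ref{def interior}]
A black hole has a compact interior if one of its slices which crosses the future event horizon can be completed to smooth initial data on $\mathbb{R}^3$.
\end{definition}

\begin{theorem}[Sketch of main theorem \ref{thm main}]
For Vlasov particles of mass $\fm>0$ and charge $\fe>0$, an extremal Kerr--Newman black hole with $Q>0$ has a compact interior exactly when $a\neq0$ or $\fe>\fm$. In these cases it can be preceded by a subextremal Reissner--Nordstr\"om horizon. If $\fm^2<\fe^2(1+\frac{a^2}{18M^2})$, it can also be formed from data with no trapped or marginally trapped surface.
\end{theorem}

The necessity is theorem \ref{thm reall}, and the case $a=0$, $\fe>\fm$ is a smoothed thin shell. The new case is $a\neq0$, where the ratio $\fe/\fm$ may be arbitrarily small. The proof has the following parts.

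\begin{enumerate}[label=\alph*.]
\item Reduce the constraint equations to a cone condition in section \ref{sec 2}, and smooth a shell satisfying that condition in section \ref{sec 3}. The junction condition is a charged version of the one in \cite{KKL}, and the smoothing is of the kind used in \cite{M} \cite{BH}.

\item Construct the region inside the shell in section \ref{sec 4}. Every metric on the sphere is that of a section of the Minkowski light cone \cite{Br}, and the dilates of this section have vanishing mass aspect function. We deform this foliation so that it carries the magnetic flux of the horizon.

\item Make the mass aspect function of the shell constant in section \ref{sec 5}. The electric field, magnetic field and torsion of an extremal horizon satisfy
\[
\int(E_h^2+B_h^2+|\eta_0|^2)=4\pi,
\]
whereas the shell needs only a quarter of the last term to carry the angular momentum. The remaining three quarters give the gain.

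\item Remove the lower bound on $\fe/\fm$ in section \ref{sec 6}. We replace matter obeying the strict mass--charge inequality by many small moving throats, each nearly extremal and each filled with weakly charged particles. The superposition of throats is in the spirit of \cite{BL}, and the slow change of data along a long neck is in the spirit of \cite{MS}.
\end{enumerate}

In the last section \ref{sec 7}, we assemble these parts and study trapped surfaces. Unlike the Cauchy hypersurfaces in \cite{KU2}, ours meet the black hole region, and we make no claim about their distant past.

\section{Einstein--Maxwell--Vlasov system and extremal horizon}\label{sec 2}

In this section, we rewrite the constraint equations as an inequality and collect the geometry of the horizon.

\subsection{Initial data}

The unknowns are a Lorentzian metric $\bg$, a closed $2$-form $F$, and a function $\ff\geq0$ on the future mass shell $\bg(p,p)=-\fm^2$ which is constant along the trajectories of the Lorentz force. They satisfy
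\[
G_{\alpha\beta}=2F_{\alpha\lambda}F_\beta{}^{\lambda}-\tfrac12F_{\lambda\sigma}F^{\lambda\sigma}\bg_{\alpha\beta}+8\pi\int p_\alpha p_\beta\,\ff\,\frac{\ed p}{p^0},
\qquad
\nabla^\beta F_{\alpha\beta}=4\pi\fe\int p_\alpha\,\ff\,\frac{\ed p}{p^0}.
\]
A spacelike hypersurface with future unit normal $n$ carries the data $z=(g,k,E,\cB)$. Here $k=\bg(\nabla n,\cdot)$, $E=F(\cdot,n)$, and the closed $2$-form $\cB$ is the pull back of $F$. Define the source $\Phi(z)=(\cE,J,q)$ by
\begin{align*}
\cE&=\tfrac12\big(\mathrm{Scal}_g+(\tr k)^2-|k|^2\big)-|E|^2-|\cB|^2,\\
J&=\dv k-\ed\tr k-2\cB(E^\sharp,\cdot),
\qquad q=2\dv E .
\end{align*}
The constraint equations are
\begin{equation}\label{eqn constraint}
\Phi(z)=8\pi\int\big(\sqrt{\fm^2+|p|^2},\,-p,\,\fe\big)\,\ff\,\ed p .
\end{equation}
A smooth solution of \eqref{eqn constraint} with compactly supported $\ff$ has a unique maximal globally hyperbolic development, which depends continuously on the data near compact parts of the initial hypersurface \cite{BC} \cite[Chapter X]{CB}.

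For $\ell>0$ introduce the open convex cone
\[
\cK_\ell=\big\{(\cE,J,q):\ q>0,\ \cE>\sqrt{|J|^2+\ell^2q^2}\big\}.
\]
We call $z$ \emph{$\ell$-admissible} if $\Phi(z)$ has compact support and its direction $\Phi/|\Phi|$ extends continuously to the support with values in $\cK_\ell$.

\begin{lemma}\label{lem vlasov}
If $z$ is $\ell$-admissible with $\ell=\fm/\fe$, then \eqref{eqn constraint} has a smooth, compactly supported solution $\ff\geq0$.
\end{lemma}
\begin{proof}
The set $\cK_\ell\cap\{q=\fe\}$ is the interior of the convex hull of the hyperboloid $\{(\sqrt{\fm^2+|p|^2},-p,\fe)\}$. Fix a point of the support, with direction $\Phi_0$, and an orthonormal frame near it. Mollifying finitely many points of the hyperboloid gives bump functions $\ff_j(p)\geq0$ whose moments span $\mathbb{R}^5$ and have $\Phi_0$ as a combination with positive coefficients. Hence there are linear functions $c_j$ with $c_j(\Phi_0)>0$ such that $\sum_jc_j(\Phi)\ff_j$ solves \eqref{eqn constraint}. This function is smooth and nonnegative near the point. Patch these solutions by a partition of unity.
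\end{proof}

\subsection{Mass aspect function}

Let $S$ be a spacelike sphere with metric $\gamma$ and Gauss curvature $K$. Let $L$ be a future outgoing null normal, and $\uL$ the other null normal with $\bg(L,\uL)=2$. Denote their expansions by $\tr\chi$ and $\tr\uchi$. The torsion and the mass aspect function are
\[
\eta=\tfrac12\bg(\nabla L,\uL),\qquad \mu=K-\tfrac14\tr\chi\tr\uchi-\dv\eta .
\]
Multiplying $L$ by a lapse function $b>0$ changes $(\tr\chi,\tr\uchi,\eta)$ to
\begin{equation}\label{eqn lapse}
(b\tr\chi,\ b^{-1}\tr\uchi,\ \eta+\ed\log b).
\end{equation}
We write $\av{\phi}=\frac1{4\pi}\int_S\phi\,\mathrm{dvol}_\gamma$, so that $\av{K}=1$.

\subsection{Review of the extremal Kerr--Newman metric}

The cones $\cK_\ell$ are invariant under scaling, so we set $M=1$. Then $a^2+Q^2=1$, and we put $R^2=1+a^2$. With $\Gamma=r^2+a^2\cos^2\theta$ and $\vartheta=\ed v-a\sin^2\theta\,\ed\varphi$, the solution in ingoing coordinates is
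\[
\bg=-\frac{(r-1)^2}{\Gamma}\vartheta^2+2\vartheta\,\ed r+\Gamma\ed\theta^2+\frac{\sin^2\theta}{\Gamma}\big((r^2+a^2)\ed\varphi-a\,\ed v\big)^2,
\qquad
F=-\ed\Big(\frac{Qr}{\Gamma}\vartheta\Big).
\]
The future event horizon is $\{r=1\}$. Its generator $L_0=\partial_v+aR^{-2}\partial_\varphi$ is a Killing field with $\nabla_{L_0}L_0=0$ there. We identify all cross-sections along the generators. They have the same metric, normal electric field $E_h$, and magnetic $2$-form $\ed\cA=B_h\,\mathrm{dvol}_\gamma$:
\begin{equation}\label{eqn horizon}
\begin{gathered}
\gamma=\Gamma\ed\theta^2+\frac{R^4\sin^2\theta}{\Gamma}\ed\varphi^2,\qquad
\cA=\frac{Qa\sin^2\theta}{\Gamma}\ed\varphi,\\
E_h=\frac{Q(1-a^2\cos^2\theta)}{\Gamma^2}>0,\qquad B_h=\frac{2Qa\cos\theta}{\Gamma^2}.
\end{gathered}
\end{equation}
For $X$ tangent to the horizon, $\nabla_XL_0=\eta_0(X)L_0$. Pairing with $\partial_r$ and using Killing's equation gives $\eta_0(X)\,\Gamma/R^2=\frac12\ed L_0^\flat(X,\partial_r)$. Therefore
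\begin{equation}\label{eqn torsion}
\eta_0=\tfrac12\ed\log\Gamma+\zeta,\qquad \zeta=-\frac{aR^2\sin^2\theta}{\Gamma^2}\ed\varphi,\qquad |\eta_0|^2=\frac{a^2\sin^2\theta}{\Gamma^2}.
\end{equation}
With $x=\cos\theta$, we have $\av{\phi}=R^2\int_0^1\phi\,\ed x$ for functions even in $x$. Since $E_h^2+B_h^2=Q^2/\Gamma^2$,
\begin{equation}\label{eqn extremal}
\av{E_h^2+B_h^2+|\eta_0|^2}=R^2\int_0^1\frac{1-a^2x^2}{(1+a^2x^2)^2}\ed x=1 .
\end{equation}

\section{Junction along a surface}\label{sec 3}

In this section, we join two initial data sets through a smooth layer of matter.

\subsection{Formulae for the source}

Let $g=\ed\tau^2+\gamma_\tau$ and $\nu=\partial_\tau$. Let $\Pi=\frac12\partial_\tau\gamma_\tau$, let $k^\top$ be the tangential part of $k$, and put
\[
H=\tr\Pi,\qquad P=\tr k^\top,\qquad \lambda=k(\nu,\nu).
\]
For the frame $L=\nu+n$, $\uL=\nu-n$ we have $\tr\chi=H+P$, $\tr\uchi=H-P$ and $\eta=k(\nu,\cdot)^\top$. The Gauss and Codazzi equations of the leaves give
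\begin{equation}\label{eqn source}
\begin{aligned}
\cE&=K-\partial_\tau H-\tfrac12(H^2+|\Pi|^2)+\lambda P+\tfrac12(P^2-|k^\top|^2)-|\eta|^2-|E|^2-|\cB|^2,\\
J(\nu)&=-\partial_\tau P+\lambda H-\Pi\cdot k^\top+\dv\eta-2\cB(E^\sharp,\nu),\\
J^\top&=\partial_\tau\eta+H\eta+\dv k^\top-\ed P-\ed\lambda-2\cB(E^\sharp,\cdot)^\top,
\end{aligned}
\end{equation}
where $K$, $\dv$ and $\ed$ refer to the leaves.

Let $z_\pm$ be data on the two sides of a sphere $S$, with $\nu$ pointing into the $+$ side. Assume that they induce the same metric and the same magnetic $2$-form on $S$. Write $[\,\cdot\,]$ for the value on the $-$ side minus the value on the $+$ side. By \eqref{eqn source}, the shell on $S$ has the source
\[
\cS=\big([H],\ [P]\nu^\flat-[\eta],\ -2[E(\nu)]\big).
\]
Thus $\cS\in\cK_\ell$ if and only if
\begin{equation}\label{eqn shell}
[E(\nu)]<0,\qquad[\tr\chi]>0,\qquad
\mu_\ell:=\tfrac14[\tr\chi][\tr\uchi]-\tfrac14|[\eta]|^2-\ell^2[E(\nu)]^2>0 .
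\end{equation}
We call $\mu_\ell$ the \emph{mass aspect function of the shell}. For the shell of section \ref{sec 5}, its first term equals the increase of $\mu$ across $S$, up to a divergence and a small error.

\subsection{Smoothing of a shell}

\begin{proposition}\label{prop junction}
Suppose that $z_+$ extends across $S$ with $\Phi(z_+)=0$, that $\Phi(z_-)\in\cK_\ell$ up to $S$, and that $\cS\in\cK_\ell$. Fix $\ell'\geq\ell$ and a collar of $S$. For small $\epsilon>0$ there are smooth data $z$, depending smoothly on $\tau_1\in[0,\epsilon]$, with the following properties.
\begin{enumerate}[label=\alph*.]
\item $z=z_+$ for $\tau\geq-\tau_1$. For $\tau\leq-2\epsilon$, the difference $z-z_-$ is $O(\epsilon)$ in every $C^j$ norm and vanishes outside the collar.
\item $\Phi(z)\in\cK_\ell$ for $\tau<-\tau_1$. Its direction extends continuously to $\tau=-\tau_1$ and lies in $\cK_{\ell'}$ there.
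\item There is a function $\xi(\tau)\in[0,1]$ such that, on a graph over $S$ of small $C^2$ norm $\varrho$, the expansion $\tr\chi$ for $z$ equals that for $z_+$ plus $\xi\cdot([\tr\chi]+O(\varrho))$, uniformly in $\epsilon$.
\end{enumerate}
The same holds with the roles of the two sides exchanged.
\end{proposition}
\begin{proof}
Write both metrics in Gaussian coordinates about $S$. The form $\cB_--\cB_+$ is closed and pulls back to zero on $S$. It therefore equals $\ed\beta$, where $\beta=\int_0^\tau\iota_\nu(\cB_--\cB_+)$.

Choose a smooth $\xi_0$ which is $0$ on $(-\infty,0]$, is $1$ on $[1,\infty)$, has $\xi_0'>0$ in between, and satisfies $\xi_0'/(\xi_0(1-\xi_0))\to\infty$ at both ends of $(0,1)$. Put $\xi(\tau)=\xi_0(-(\tau+\tau_1)/\epsilon)$. Choose a diffeomorphism $\psi$ of $[0,1]$ with $0<\psi'\leq1+\epsilon_1$ and $\psi'(0)=\epsilon_1$. Define
\begin{align*}
\gamma&=\gamma_++\int_0^\tau\xi\,\partial_\tau(\gamma_--\gamma_+),&
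\cB&=\cB_++\ed\int_0^\tau\xi\,\partial_\tau\beta,\\
k&=k_++\xi\,(k_--k_+),&
E&=E_++\psi(\xi)(E_--E_+).
\end{align*}
Since $\xi$ is monotone, both integrals and their tangential derivatives are $O(|\tau|\xi)$. This proves c.

Let $\cS_\psi$ be $\cS$ with its last entry multiplied by $\psi'(\xi)$. Fix $\epsilon_1$ so small that $\cS_\psi$ stays in a compact subset of $\cK_\ell$, and lies in $\cK_{\ell'}$ when $\xi=0$.

Consider $-2\epsilon\leq\tau\leq0$. By \eqref{eqn source}, the terms of $\Phi(z)$ in which $\xi$ is differentiated add up to $|\xi'|(\cS_\psi+O(\epsilon))$. The other terms equal $\Psi(\xi)+O(\epsilon\xi)$, where $\Psi$ is smooth in $\xi$ and the point, $\Psi(0)=0$, and $\Psi(1)=\Phi(z_-)+O(\epsilon)$. Now $\Psi(\xi)=\xi\Psi(1)+O(\xi(1-\xi))$ and $\xi(1-\xi)\leq C\epsilon|\xi'|$. Hence
\[
\Phi(z)=|\xi'|\big(\cS_\psi+O(\epsilon)\big)+\xi\big(\Phi(z_-)+O(\epsilon)\big).
\]
This lies in the convex cone $\cK_\ell$ wherever $\xi>0$. As $\tau\uparrow-\tau_1$ we have $\xi/|\xi'|\to0$, which gives the statement on the direction.

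For $\tau\leq-2\epsilon$, the two integrals differ from $\gamma_--\gamma_+$ and $\beta$ by tensors of size $O(\epsilon)$ which do not depend on $\tau$. Cut these tensors off over a fixed interval at the far end of the collar. The open condition $\Phi\in\cK_\ell$ persists, so a.\ and b.\ hold. The last assertion follows by reversing $\tau$, which leaves $\cS$ unchanged.
\end{proof}

\section{Magnetised light cone}\label{sec 4}

In this section, $\gamma$ is any metric on the sphere and $\cA$ is any $1$-form with $\dv\cA=0$. All norms and operators on the sphere refer to $\gamma$. Put
\[
\ed\cA=B\,\mathrm{dvol}_\gamma,\qquad Z=\ed\cA(\cdot,\cA^\sharp),\qquad c=\max|\cA|^2 .
\]

\subsection{Construction of the collar}

Let $\sigma>0$ be small. On $[\sigma,1]$ choose $\phi(s)$ which vanishes near $\sigma$, equals $s^2$ for $s\geq3\sigma$, and satisfies $|\phi'|\leq Cs$ with $C$ independent of $\sigma$. Set
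\[
\kappa=\frac{c\,\phi'^2}{s}+\sigma,\qquad\eta=\frac{\phi^2}{s^2}Z.
\]
Let $y$ be the solution on $[\sigma,1]\times\mathbb{S}^2$ of the propagation equation
\begin{equation}\label{eqn y}
\partial_sy+\kappa y=K-\dv\eta-|\eta|^2-\frac{\phi^2}{s^2}B^2-\sigma,\qquad y|_{s=\sigma}=\sigma(K-1).
\end{equation}
This is the propagation equation of the transversal expansion \cite[(6.9)]{L}, with a matter term. For small $\delta,\sigma'>0$ define the \emph{collar} by
\begin{equation}\label{eqn collar}
\begin{gathered}
g=\delta^2\ed s^2+s^2\gamma,\qquad \lambda=\frac\kappa\delta,\qquad k(\nu,\cdot)^\top=\eta,\qquad k^\top=\frac P2s^2\gamma,\qquad P=\frac{2}{\delta s}-\frac{\delta y}{s^2},\\
\cB=\ed(\phi\cA),\qquad E=-\frac{\phi'}{\delta}\cA+\frac{\sigma'}{s}\nu^\flat .
\end{gathered}
\end{equation}
Its leaves have
\begin{equation}\label{eqn expansions}
\tr\chi=\frac4{\delta s}-\frac{\delta y}{s^2},\qquad\tr\uchi=\frac{\delta y}{s^2}.
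\end{equation}

\begin{lemma}\label{lem collar}
Fix $\ell$ and $\sigma$. If $\delta$ and then $\sigma'$ are small, then $\Phi\in\cK_\ell$ and $\tr\chi>0$ on the collar. Moreover
\begin{equation}\label{eqn mean y}
\lim_{\sigma\to0}\av{y|_{s=1}}\geq1-\tfrac43c-\tfrac13\av{B^2}-\tfrac15\av{|Z|^2}.
\end{equation}
\end{lemma}
\begin{proof}
First take $\sigma'=0$. The electromagnetic terms in \eqref{eqn source} are
\[
|E|^2+|\cB|^2=\frac{2\phi'^2|\cA|^2}{\delta^2s^2}+\frac{\phi^2B^2}{s^4},\qquad
2\cB(E^\sharp,\cdot)=\frac{2\phi'^2|\cA|^2}{\delta^2s^2}\nu^\flat+\frac{2\phi\phi'}{\delta s^2}Z .
\]
Using $H=2/(\delta s)$, the identity $\partial_s(s^2\eta)=2\phi\phi'Z$, and \eqref{eqn y}, we obtain
\[
\cE+J(\nu)=\frac{4(\kappa s-\phi'^2|\cA|^2)}{\delta^2s^2}+O(1),\qquad
\cE-J(\nu)=\frac{\sigma}{s^2}+\frac{\delta^2y^2}{4s^4},\qquad
J^\top=\frac{\delta\,\ed y}{2s^2}.
\]
Since $\kappa s-\phi'^2|\cA|^2\geq\sigma s$, we have $\cE>|J|$ for small $\delta$. For $\sigma'>0$ the charge density is $q=2\sigma'/(\delta s^2)$, because $\dv\cA=0$. Thus $\Phi\in\cK_\ell$ for small $\sigma'$.

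The coefficient $\kappa$ is constant on each leaf, so \eqref{eqn y} can be integrated over the sphere. As $\sigma\to0$, we have $\kappa\to4cs$ and
\[
\av{y|_{s=1}}\to\int_0^1e^{-2c(1-s^2)}\big(1-s^4\av{|Z|^2}-s^2\av{B^2}\big)\ed s .
\]
Then \eqref{eqn mean y} follows from $1-2c(1-s^2)\leq e^{-2c(1-s^2)}\leq1$.
\end{proof}

\subsection{Construction of the core}

\begin{lemma}\label{lem core}
Fix $\ell$ and $\sigma$. If $\delta$ and then $\sigma'$ are small, there is a spacelike ball in Minkowski spacetime, with $F=0$, which meets the collar at $s=\sigma$ in a shell with source in $\cK_\ell$. Away from its centre, it is foliated up to its boundary by spheres with $\tr\chi>0$.

The ball can be replaced by a spacelike annulus in any subextremal Reissner--Nordstr\"om spacetime of sufficiently small mass. This annulus crosses the future event horizon and ends at a trapped sphere of symmetry, where its normal is any prescribed spherically symmetric one.
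\end{lemma}
\begin{proof}
Write $\gamma=e^{2w}\mathring\gamma$ with $\mathring\gamma$ the unit round metric. The section $r=\sigma e^w$ of the future light cone of the origin has metric $\sigma^2\gamma$. On it, let $L$ be $2b/(\delta\sigma)$ times the position vector, with $b$ constant. The shear and torsion vanish, and the Gauss equation gives
\[
\tr\chi=\frac{4b}{\delta\sigma},\qquad\tr\uchi=\frac{\delta K}{b\sigma}.
\]
At $s=\sigma$ the collar has $\eta=0$, $\cB=0$, $\tr\uchi=\delta(K-1)/\sigma$ and $E(\nu)=\sigma'/\sigma$. Choose $b>1$ with $K/b>K-1$. Both $[\tr\chi]$ and $[\tr\uchi]$ are then positive for small $\delta$, and \eqref{eqn shell} holds for small $\sigma'$.

Appendix \ref{app slices} provides a spacelike ball with this boundary and this normal frame, foliated by sections of outgoing light cones. It also provides the annulus. The outer boundary of the annulus has the same metric $\sigma^2\gamma$, and its other boundary data converge to those above as the mass tends to zero. So \eqref{eqn shell} persists.
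\end{proof}

\section{Cross-section of horizon with constant mass aspect function}\label{sec 5}

In this section, we attach the collar to the extremal horizon. We take $(\gamma,\cA)$ from \eqref{eqn horizon}, so that $B=B_h$ and $y$ is axisymmetric.

\subsection{Formulae for a general cross-section}

\begin{lemma}\label{lem section}
Let $f$ be an axisymmetric function on the sphere. On the cross-section $\{v=f/\delta\}$ of the horizon, with null normal $L=(\delta^2\Gamma)^{-1}L_0$, we have
\[
\tr\chi=0,\qquad \eta=\zeta-\tfrac12\ed\log\Gamma,\qquad\tr\uchi=-2\delta\dv(\Gamma\nabla f)+O(\delta^2).
\]
\end{lemma}
\begin{proof}
The first two formulae follow from \eqref{eqn lapse} and \eqref{eqn torsion}. The third is a case of the transformation formulae of \cite[Section 4.3]{L}, and we check it directly.

Let $\uL_0$ and $\uchi_0$ belong to the sections $v=\mathrm{const}$, and use angular coordinates constant along $L_0$. The section $v=h$ has tangent vectors $e_i=\partial_i+h_iL_0$ and conjugate null normal $\uL_h=\uL_0-2\nabla h-|\ed h|^2L_0$. Moreover
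\[
\nabla_{e_i}e_j=\nabla_{\partial_i}\partial_j+(\partial_i\partial_jh+h_i\eta_{0j}+h_j\eta_{0i})L_0 .
\]
Pairing with $-\uL_h$ and taking the trace gives the expansion $\tr\uchi_0-2\Delta h-4\eta_0(\nabla h)$. For axisymmetric $h$, this is $\tr\uchi_0-2\Gamma^{-1}\dv(\Gamma\nabla h)$. Here $\tr\uchi_0$ does not depend on $v$. Take $h=f/\delta$ and multiply by $\delta^2\Gamma$.
\end{proof}

The lapse $\Gamma^{-1}$ is chosen so that $\tr\uchi$ is a divergence to leading order. Let the $-$ side be the collar at $s=1$, and the $+$ side be this cross-section. By \eqref{eqn expansions} and lemma \ref{lem section},
\begin{equation}\label{eqn mu}
\begin{gathered}
\mu_\ell=2\dv(\Gamma\nabla f)+W_\ell+O(\delta+\sigma'),\\
W_\ell=y|_{s=1}-\tfrac14\big|\zeta-\tfrac12\ed\log\Gamma-Z\big|^2-\ell^2E_h^2 .
\end{gathered}
\end{equation}

\subsection{Estimate of the mean value}

\begin{lemma}\label{lem mean}
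If $\ell^2<1+\frac{a^2}{18}$, then $\av{W_\ell}>0$ for small $\sigma$.
\end{lemma}
\begin{proof}
From \eqref{eqn horizon},
\[
c=\frac{Q^2a^2}{R^4},\qquad Z=-\frac{Q^2}{R^2\Gamma}\ed\log\Gamma,\qquad |Z|^2=\frac{4Q^4a^4x^2(1-x^2)}{R^4\Gamma^5}.
\]
Since $0\leq Q^2/(R^2\Gamma)\leq1$ and $\zeta$ is orthogonal to $\ed\Gamma$, we have $|\zeta-\frac12\ed\log\Gamma-Z|\leq|\eta_0|$. By \eqref{eqn mean y} and \eqref{eqn extremal},
\begin{equation}\label{eqn gain}
\lim_{\sigma\to0}\av{W_1}\geq\tfrac34\av{|\eta_0|^2}+\tfrac23\av{B_h^2}-\tfrac43c-\tfrac15\av{|Z|^2}.
\end{equation}
The mean of $x^2$ is $\frac15$ for the probability measure $\frac32(1-x^2)\ed x$ on $[0,1]$, and $\frac35$ for $3x^2\ed x$. Jensen's inequality gives
\[
\av{|\eta_0|^2}\geq\frac{2a^2R^2}{3(1+\frac15a^2)^2}\geq\frac23a^2,\qquad
\av{B_h^2}\geq\frac{4Q^2a^2R^2}{3(1+\frac35a^2)^4}\geq\frac43c .
\]
Here we used $(1+\frac15a^2)^2\leq1+a^2$ and $(1+\frac35a^2)^4\leq(1+a^2)^3$, which follow for $a^2\leq1$ by expanding both sides. Also $\av{|Z|^2}\leq\frac8{15}a^4$ and $c\leq a^2(1-a^2)$. Hence the right side of \eqref{eqn gain} is at least
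\[
\tfrac12a^2-\tfrac49a^2(1-a^2)-\tfrac8{75}a^4\geq\tfrac1{18}a^2 .
\]
Finally $\av{W_\ell}=\av{W_1}-(\ell^2-1)\av{E_h^2}$, and $0<\av{E_h^2}\leq1$ by \eqref{eqn extremal}.
\end{proof}

\subsection{Choice of the cross-section}

\begin{proposition}\label{prop outer}
Let $\ell^2<1+\frac{a^2}{18}$. If $\sigma$, then $\delta$, then $\sigma'$ are small, there is a slice of the extremal Kerr--Newman spacetime which meets the collar at a horizon cross-section in a shell with source in $\cK_\ell$. The slice extends behind the horizon and is a Boyer--Lindquist slice near infinity.
\end{proposition}
\begin{proof}
Fix $\sigma$ by lemma \ref{lem mean}. The function $W_\ell$ is axisymmetric and independent of $\delta$ and $\sigma'$. Let $\overline{W_\ell}>0$ be its mean value, and solve the elliptic equation
\[
2\dv(\Gamma\nabla f)=\overline{W_\ell}-W_\ell
\]
for an axisymmetric $f$. By \eqref{eqn mu}, $\mu_\ell=\overline{W_\ell}+O(\delta+\sigma')$ is positive. Also $[\tr\chi]=4/\delta+O(\delta)>0$ and $[E(\nu)]=\sigma'-E_h<0$. Both sides have metric $\gamma$ and magnetic $2$-form $\ed\cA$. A slice through this cross-section with this normal frame is constructed in appendix \ref{app slices}.
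\end{proof}

\section{Concentration of charge}\label{sec 6}

In this section, we pass from $\cK_1$ to the smaller cone $\cK_\ell$, where $\ell\geq1$ is arbitrary. We write $\dot\Phi$ for the linearisation of $\Phi$ at the Euclidean data $(g_{\mathrm{euc}},0,0,0)$.

\subsection{A single throat}

\begin{lemma}\label{lem model}
For each $\bfm\in\cK_1\subset\mathbb{R}^5$ there is a smooth $w=(h,k,E,A)$ on $\mathbb{R}^3$ such that $z_w=(g_{\mathrm{euc}}+h,k,E,\ed A)$ is an initial data set with the following properties.
\begin{enumerate}[label=\alph*.]
\item The derivatives of order $j$ of $h,A$ are $O(|X|^{-1-j})$, and those of $k,E$ are $O(|X|^{-2-j})$.
\item $\Phi(z_w)\in\cK_\ell$. Its norm and its distance to $\partial\cK_\ell$ are both comparable to $(1+|X|)^{-7/2}$.
\item $\int_{\mathbb{R}^3}\dot\Phi(w)\,\ed X=\bfm$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\bfm=8\pi(m_0U,q_0)$ with $U$ a future unit timelike vector, so that $m_0>q_0>0$. For $0<\alpha'\ll\alpha\ll1$ put $m(r)=m_0-\alpha r^{-1/2}$ and $e(r)=q_0-\alpha'r^{-1/2}$. Consider
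\[
\bg=-N\ed t^2+N^{-1}\ed r^2+r^2\mathring\gamma,\qquad N=1-\frac{2m}{r}+\frac{e^2}{r^2},\qquad F=\frac{e}{r^2}\ed r\wedge\ed t .
\]
The largest zero $r_1$ of $N$ is simple and exceeds $q_0$. For $r>r_1$, the Einstein tensor minus its electromagnetic part is, in the static orthonormal frame,
\[
\alpha r^{-7/2}\operatorname{diag}(1,-1,\tfrac34,\tfrac34)+O(\alpha'r^{-9/2}).
\]
The electric current is a positive multiple of $\partial_t$, of size comparable to $\alpha'r^{-7/2}$ at infinity.

Take a hypersurface which is $\{t=0\}$ for bounded $r$, and bends slowly at large $r$ into a boosted hyperplane, staying uniformly spacelike. The displayed tensor maps its unit normal to a uniformly timelike vector. Hence a.\ and b.\ hold away from $r=r_1$ once $\alpha'/\alpha$ is small. The integral in c.\ is $8\pi$ times the ADM energy-momentum and charge. By Lorentz covariance of these flux integrals, a suitable boost gives c.

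It remains to fill in the minimal sphere $r=r_1$. For data $g=\ed s^2+r(s)^2\mathring\gamma$, $E=e(s)r^{-2}\ed s$, $k=0$ and $\cB=0$, we have
\[
\Phi=\Big(\frac{1-r_s^2-2rr_{ss}}{r^2}-\frac{e^2}{r^4},\ 0,\ \frac{2e_s}{r^2}\Big).
\]
Attach a long cylinder of radius $r_1$ and close it by a hemisphere. On the cylinder, $\cE\geq r_1^{-2}-q_0^2r_1^{-4}>0$ whenever $0\leq e\leq q_0$, and on the hemisphere $\cE$ is larger. Mollify $r(s)$ at the two $C^{1,1}$ joins. Since $\cE$ is affine in $r_{ss}$, it stays positive. If the cylinder is long enough, we can let $e$ increase from $0$ at the tip to its given values slightly outside $r_1$, with $e_s/r^2$ smooth, positive and small compared with $\cE/\ell$. This gives b.\ everywhere.
\end{proof}

\subsection{Superposition of throats}

\begin{proposition}\label{prop concentration}
Let $\mathcal U$ be open and $\mathcal C\subset\mathcal U$ compact. Suppose that $\Phi(z)\in\cK_1$ on $\mathcal U$ and $\Phi(z)\in\cK_\ell$ on $\mathcal U\setminus\mathcal C$. Then there are smooth data $z'$, equal to $z$ outside a compact subset of $\mathcal U$, with $\Phi(z')\in\cK_\ell$ on $\mathcal U$.
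\end{proposition}
\begin{proof}
\textbf{\textit{Step i. Decomposition of the source.}}
At a point of $\mathcal C$, subtract a small element of $\cK_\ell$ from $\Phi(z)$ to obtain some $\bfm\in\cK_1$. Extend $\bfm$ as a constant in a local orthonormal frame. Then $\Phi(z)-\bfm\in\cK_\ell$ nearby. By compactness and convexity, there are finitely many such $\bfm_j$ and cut-off functions $n_j\geq0$, with $\sum n_j\leq1$ and $\sum n_j=1$ near $\mathcal C$, such that
\[
\Phi_*:=\Phi(z)-\sum_jn_j\bfm_j\in\cK_\ell\quad\text{on }\mathcal U .
\]
We work in a fixed compact neighbourhood of the supports of the $n_j$, where $\Phi_*$ stays away from $\partial\cK_\ell$.

\textbf{\textit{Step ii. Position of the throats.}}
Let $d\to0$, and put $\varepsilon=d^3$ and $D=d^{1/2}$. Divide the region into cells with diameter and inradius comparable to $d^{3/4}$. In each cell choose $\lfloor\varepsilon^{-1}\int_{\mathrm{cell}}n_j\rfloor$ centres of type $j$, for each $j$. Do this so that all the centres $x_i$ are at least $c_0d$ apart, for a fixed $c_0>0$.

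Let $\xi$ be a cut-off function equal to $1$ on $|X|\leq\frac12$ and supported in $|X|<1$. At a centre $x_i$ of type $j$, use the normal coordinates $X$ of the $j$-th frame. With $w=(h,k,E,A)$ given by lemma \ref{lem model} for $\bfm_j$, set
\[
w_i=\xi(X/D)\,w^\varepsilon(X),\qquad w^\varepsilon(X)=(h,\varepsilon^{-1}k,\varepsilon^{-1}E,A)(X/\varepsilon).
\]
Define $z'$ by adding all the $w_i$ to $z$, the last entries through their exterior derivatives.

Fix a point $x$. If no centre lies within distance $D$, then $x\notin\mathcal C$ and nothing has changed at $x$. Otherwise let $x_0$ be a nearest centre, and put
\[
s=\varepsilon+\operatorname{dist}(x,x_0),\qquad \Theta=1+\varepsilon^{3/2}s^{-7/2}.
\]
Let $\sum'$ denote the sum over the other centres within distance $D$ of $x$. By their separation,
\begin{equation}\label{eqn sums}
\textstyle\sum'\varepsilon\operatorname{dist}(x,x_i)^{-p}\ \lesssim\ D^2,\ D,\ |\log d|,\ d^{-1/2}\qquad\text{for }p=1,\ 2,\ 3,\ \tfrac72\text{ respectively}.
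\end{equation}

\textbf{\textit{Step iii. Estimate of the interaction.}}
In coordinates, $\Phi$ is a linear expression in the terms $(\partial^2g,\partial k,\partial E)$, which we call of order two, plus a quadratic expression in the terms $(\partial g,k,E,\cB)$ of order one. The coefficients depend smoothly on $g$, the term of order zero. At $x$, the terms of order zero, one and two are bounded by constant multiples of
\[
\varepsilon s^{-1},\ \varepsilon s^{-2},\ \varepsilon s^{-3}\quad\text{for }w_0,
\qquad\qquad
d,\ D,\ |\log d|\quad\text{for }\textstyle\sum'w_i .
\]
In each of the normal charts, $g-g_{\mathrm{euc}}=O(d)$. Therefore
\begin{equation}\label{eqn expansion}
\Phi(z')=\Phi(z)+\Phi(z_{w_0})+\textstyle\sum'\dot\Phi(w_i)+O\big(d\varepsilon s^{-3}+\varepsilon s^{-2}+D\big),
\end{equation}
where $\Phi(z_{w_0})$ and $\dot\Phi(w_i)$ are computed on the Euclidean background of their own charts.

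Indeed, the changes of the coefficients in front of the terms of order two contribute $d\varepsilon s^{-3}$ for $w_0$, and $(\varepsilon s^{-1}+d)|\log d|$ for $z$ and the other $w_i$. The change of the coefficients in front of the square of $w_0$ contributes $d\varepsilon^2s^{-4}$. All other quadratic terms, and the changes of chart, contribute $\varepsilon s^{-2}+D$. Since $\varepsilon\leq s\leq2D$, this gives \eqref{eqn expansion}.

The error is $o(\Theta)$ uniformly in $x$, because
\[
d\varepsilon s^{-3}=d^{1/7}(\varepsilon^{3/2}s^{-7/2})^{6/7},\qquad
\varepsilon s^{-2}=d^{3/7}(\varepsilon^{3/2}s^{-7/2})^{4/7}.
\]

\textbf{\textit{Step iv. The linear terms.}}
By lemma \ref{lem model}, $\dot\Phi(w)=\Phi(z_w)+O(|X|^{-4})=O(|X|^{-7/2})$. Write
\[
\dot\Phi(w_i)=\xi(X/D)\,\dot\Phi(w^\varepsilon)+\varepsilon D^{-3}G_j(X/D),
\]
where the last term collects the derivatives of $\xi$. By \eqref{eqn sums}, the first terms sum to $O(\varepsilon^{1/2}d^{-1/2})=O(d)$.

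The functions $G_j$ are supported in $\frac12\leq|X|\leq1$ and are bounded in $C^1$ uniformly in $d$. Since $\dot\Phi(w_i)$ has integral zero, part c.\ of lemma \ref{lem model} gives $\int G_j\to-\bfm_j$. The second terms therefore form Riemann sums of relative mesh $d^{3/4}/D\to0$, and
\[
\textstyle\sum'\dot\Phi(w_i)=-\sum_jn_j(x)\bfm_j+o(1).
\]
Removing the cut-off from $w_0$ changes $\Phi(z_{w_0})$ by $O(\varepsilon D^{-3})=o(1)$. Thus \eqref{eqn expansion} becomes
\[
\Phi(z')=\Phi_*+\varepsilon^{-2}\Phi(z_w)(X/\varepsilon)+o(\Theta).
\]
The first two terms lie in the cones $\cK_\ell$ of the metrics of $z$ and $z_{w^\varepsilon}$, at distances $\gtrsim1$ and $\gtrsim\varepsilon^{3/2}s^{-7/2}$ from their boundaries. Passing to orthonormal frames of $z'$ changes these terms by relative amounts $O(\varepsilon s^{-1}+d)$ and $O(d)$, which is $o(\Theta)$ in total. By convexity, their sum has distance $\gtrsim\Theta$ from $\partial\cK_\ell$. Hence $\Phi(z')\in\cK_\ell$ for small $d$.
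\end{proof}

\section{Formation of extremal Kerr--Newman black holes}\label{sec 7}

In this section, we state and prove the main theorem.

\subsection{Statement of main theorem}

\begin{definition}\label{def interior}
A \emph{compact interior} of an extremal Kerr--Newman black hole is a smooth solution $(z,\ff)$ of \eqref{eqn constraint} on $\mathbb{R}^3$, with $\ff$ compactly supported, such that the following holds outside a ball. The function $\ff$ vanishes, and $z$ is induced on a spacelike hypersurface of the Kerr--Newman spacetime which starts behind the future event horizon, crosses it in a cross-section $S$, and is a Boyer--Lindquist slice near infinity.
\end{definition}

By uniqueness, the development of such data contains the exterior region and the event horizon of extremal Kerr--Newman to the future of the slice. We call a closed spacelike surface \emph{weakly trapped} if both of its future null expansions are nonpositive.

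\begin{theorem}\label{thm main}
Let $\fm,\fe,Q>0$ and $M^2=a^2+Q^2$.
\begin{enumerate}[label=\Alph*.]
\item The extremal Kerr--Newman black hole with parameters $(M,a,Q)$ has a compact interior if and only if $a\neq0$ or $\fe>\fm$.
\item In these cases, the interior can be chosen so that $S$ encloses a piece of a subextremal Reissner--Nordstr\"om slice containing a cross-section of its future horizon and trapped spheres. In particular, the third law fails.
\item If $\fm^2<\fe^2(1+\frac{a^2}{18M^2})$, there is a compact interior whose development has a Cauchy hypersurface $\Sigma'\cong\mathbb{R}^3$ containing no weakly trapped surface.
\end{enumerate}
\end{theorem}

\subsection{Construction of the initial data}

\begin{proof}[Proof of parts A and B]
If $\fe\leq\fm$, then \eqref{eqn constraint} shows that the local mass--charge inequality holds in every frame. For $a=0$, theorem \ref{thm reall} then excludes a compact interior.

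Now suppose that $a\neq0$ or $\fe>\fm$, and put $\ell=\fm/\fe$. Let $\ell_0=\ell$ if $\ell^2<1+\frac{a^2}{18}$. Otherwise $a\neq0$ and $\ell>1$, and we let $\ell_0=1$. In both cases $\ell_0\leq\ell$ and $\ell_0^2<1+\frac{a^2}{18}$.

Choose $\sigma,\delta,\sigma'$ so that proposition \ref{prop outer} holds for $\ell_0$, and lemmas \ref{lem collar} and \ref{lem core} hold for $\ell$. The flat core, the collar and the Kerr--Newman exterior form a copy of $\mathbb{R}^3$ with two shells. Smooth both by proposition \ref{prop junction} with $\ell'=\ell$, taking $\tau_1>0$ at the outer shell.

The resulting data are $\ell_0$-admissible, and the direction of the source lies in $\cK_\ell$ near the boundary of its support. If $\ell_0\neq\ell$, apply proposition \ref{prop concentration} with $\mathcal U=\{\Phi\neq0\}$. In either case we obtain $\ell$-admissible data, and lemma \ref{lem vlasov} completes the proof of part A.

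For part B, replace the flat core by the annulus of lemma \ref{lem core}, with small mass $m_1$ and charge $0<q_1\ll m_1$. We have to fill in its inner boundary, a trapped round sphere of radius $r_1$ close to $2m_1$.

Use a second collar and flat core, with $\gamma=r_1^2\mathring\gamma$ and $\cA=0$. On this collar $\eta=0$, and $y|_{s=1}$ is a constant close to $r_1^{-2}$. On the trapped sphere $\tr\chi<0$, and a large constant lapse in \eqref{eqn lapse} makes $\tr\uchi$ as small as we wish. Hence $[\tr\chi]>0$, $[E(\nu)]<0$, and
\[
\mu_\ell\geq\tfrac12r_1^{-2}-\ell^2q_1^2r_1^{-4}>0
\]
for small parameters of the second collar. Smooth all four shells and conclude as before. None of these steps changes the Reissner--Nordstr\"om annulus.
\end{proof}

\subsection{Absence of trapped surfaces}

We now use the data with flat core and $\ell_0=\ell$, and allow any $\tau_1\in[0,\epsilon]$ at the outer shell. Let $\Sigma$ be the initial hypersurface and $\mathbb B\subset\Sigma$ the closed ball bounded by $S$.

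\begin{lemma}\label{lem barrier}
If the smoothing layers are thin, the interior of $\mathbb B$ is swept out by a continuous nested family of smooth spheres with $\tr\chi>0$. The family starts from a point and converges to $S$.
\end{lemma}
\begin{proof}
In the core and the collar, use the foliations of lemmas \ref{lem core} and \ref{lem collar}. In the inner layer, use the Gaussian leaves. By proposition \ref{prop junction}, their expansion is a convex combination of two positive values, up to a small error.

Near $S$, we construct an optical function behind the Kerr--Newman horizon. Let $r_*'=(r^2+a^2)/(r-1)^2$, and put $u=v-2r_*(r)+h(r,\theta)$ for $r<1$. The eikonal equation is
\[
(r-1)^2h_r^2-2(r^2+a^2)h_r+h_\theta^2+a^2\sin^2\theta=0 .
\]
It is noncharacteristic at $r=1$, so it has a smooth solution near $r=1$ with $h|_{r=1}=0$. The null generator $-\nabla u$ is future directed, and its direction tends to that of $L_0$. Its expansion satisfies
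\[
-\Gamma\,\Box u=2r-\partial_r\big((r-1)^2h_r\big)-\mathring\Delta h\longrightarrow2\qquad(r\to1).
\]
Since $r_*'\sim R^2(r-1)^{-2}$, the level sets of $u$ cut the Kerr--Newman slice in nested spheres $r=1-\varrho+O(\varrho^2)$, where the error is measured in $C^2$. For small $\varrho>0$, these spheres have $\tr\chi>0$ in the Kerr--Newman data.

By part c.\ of proposition \ref{prop junction}, they also have $\tr\chi>0$ in the smoothed data, for $\varrho\leq\varrho_0$ with $\varrho_0$ independent of $\epsilon$. Take $\epsilon\ll\varrho_0$, and interpolate linearly between the sphere $\varrho=\varrho_0$ and a leaf $\tau=-C\varrho_0$ of the collar inside it. The interpolating spheres are $C^2$ close to $S$ and lie where the data are close to those of the collar. So they have $\tr\chi>0$ as well.
\end{proof}

\begin{proof}[Proof of part C]
First take $\tau_1=0$. Let $\Sigma'$ be a Cauchy hypersurface which lies slightly in the past of $\Sigma$ near $\mathbb B$, nowhere in its future, and agrees with it near infinity. Follow the outgoing null normal geodesics of $S$ backwards to $\Sigma'$. We claim that along each of them
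\begin{equation}\label{eqn flux}
\int\mathrm{Ric}(L,L)>0 .
\end{equation}
By the proof of lemma \ref{lem vlasov}, near each point of $S$ the function $\ff$ is positive on the inner side for a fixed open set of momenta. Start a particle with such a momentum from a point of the geodesic just before $S$. Its trajectory is timelike, so it crosses $\Sigma$ just inside $S$. Thus $\ff$ does not vanish at the starting point. This gives \eqref{eqn flux}, since the null energy condition holds everywhere.

For small $\tau_1$, the same linear functions $c_j$ can be used in lemma \ref{lem vlasov}, so $(z,\ff)$ depends continuously on $\tau_1$. Hence \eqref{eqn flux} persists for some $\tau_1>0$, which we now fix.

Suppose that $T\subset\Sigma'$ is weakly trapped. In a globally hyperbolic spacetime satisfying the null energy condition, such a surface is not visible from a regular future null infinity \cite[Theorem 6.1]{CGS}. Every point of $\Sigma\setminus\mathbb B$ is visible, so the compact set $J^+(T)\cap\Sigma$ lies in $\mathbb B$.

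Among the spheres of lemma \ref{lem barrier} and $S$, let $S'$ be the outermost one which meets $J^+(T)$. It does not meet $I^+(T)$. So a point of contact is joined to $T$ by a null geodesic which is normal to $T$ and is the outgoing normal of $S'$. The second variation with parallel variation fields gives
\[
\tr\chi_{S'}\leq\tr\chi_T-\int\mathrm{Ric}(L,L)\leq0 .
\]
By lemma \ref{lem barrier}, $S'=S$. Then $\tr\chi_{S'}=0$, which contradicts \eqref{eqn flux}.
\end{proof}

\appendix
\section{Slices with prescribed boundary}\label{app slices}

\emph{The Kerr--Newman exterior.} The hypersurface $v=V(r,\theta)$ is spacelike exactly when
\begin{equation}\label{eqn spacelike}
(r-1)^2V_r^2-2(r^2+a^2)V_r+V_\theta^2+a^2\sin^2\theta<0 .
\end{equation}
This condition is convex in $V_r$. At $r=1$, the admissible values of $V_r$ correspond to the normalisations of $L$.

Let $h(\theta)$ be the required value of $V$ at $r=1$. Let $0\leq\xi\leq1$ be a cut-off function supported in $(-1,1)$ and equal to $1$ near $0$. For large $\Lambda$, the function
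\[
V=\xi\big(\Lambda^{2/3}(r-1)\big)h+\Lambda(r-1)
\]
satisfies \eqref{eqn spacelike} on $|r-1|\leq\Lambda^{-2/3}$. Continue it outwards by a function of $r$ alone. The admissible slopes then form an interval containing the Boyer--Lindquist slope $(r^2+a^2)/(r-1)^2$, so we can pass to that slope.

To obtain a given admissible slope $V_1(\theta)$ at $r=1$, add $(V_1-\Lambda)\int_1^r\xi((r'-1)/\epsilon)\,\ed r'$ with $\epsilon$ small, and cut off the resulting $O(\epsilon)$ offset over a fixed interval. Convexity preserves \eqref{eqn spacelike}.

\emph{The core.} In the metric $-N\ed u^2-2\ed u\,\ed r+r^2\mathring\gamma$, the hypersurface $r=\mathsf r(u,\cdot)$ is spacelike exactly when
\[
N+2\mathsf r_u+\mathsf r^{-2}|\ed\mathsf r|^2_{\mathring\gamma}<0 ,
\]
where $\ed$ is the differential on the sphere. First let $N=1$. Choose a smooth path of positive functions, with negative derivative, from $\sigma e^w$ to constants. Traversing it in a short interval of $u$ gives a spacelike hypersurface. Its boundary slope can be prescribed as above. Complete it to a ball in spherical symmetry. The level sets of $u$ on this ball are sections of outgoing light cones, so they have $\tr\chi>0$.

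For a Reissner--Nordstr\"om function $N$ of small mass, the same function $\mathsf r$ is spacelike where it is not spherically symmetric. In the remaining region, continue it as a graph $v=V(r)$ in ingoing coordinates, with $V'>0$ and $NV'<2$. Such a graph crosses the future horizon, and its slope at a trapped sphere can be any positive number.

\end{document}
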